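\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}
\def\e{\varepsilon}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}
\title{Polynomial bounds on the complexity of polygonal billiards}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Krueger, Nogueira and Troubetzkoy state that in a typical polygon, along a
subsequence, the number of saddle connections grows with exponent $2$ and the
complexity with exponent $3$. The aim of this note was a simpler proof of that
theorem, and we fall short of it: we obtain exponents $\alpha$ and $\alpha+1$
with $2\le\alpha<\infty$, but we do not prove $\alpha=2$. We show by an example
that the original proof of the upper bound has a gap. In its place we prove,
by an elementary argument, that the number of saddle connections and the
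complexity grow at most polynomially in every polygon.
\end{abstract}
\maketitle

\section{Introduction}
How many billiard orbits of a given length join two corners of a polygon? Such
orbits are called saddle connections. Write $N_g(t)$ for the number of those of
length at most $t$, and $N_c(n)$ for the number of those with at most $n$
links. The complexity $p(n)$ counts the sequences of $n$ sides that an orbit
can hit in succession.

Katok proved that these functions are subexponential \cite{Ka1}, and
conjectured that $N_c(n)=O(n^{2+\e})$ for every $\e>0$ \cite{Ka2}. For rational
polygons Masur obtained quadratic lower and upper bounds on $N_g$
\cite{Ma1,Ma2}. Cassaigne, Hubert and Troubetzkoy expressed $p$ as the
summatory function of $N_c$ in convex polygons \cite{CHT}. Scheglov proved
$N_c(n)=O(e^{n^\e})$ for almost every triangle \cite{Sc}.

The closest work is that of Krueger, Nogueira and Troubetzkoy. Their main
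theorem \cite[Theorem 1]{KNT} asserts that, for each polygon in a dense
$G_\delta$-set, there are integers $m_1<m_2<\cdots$ such that
\begin{equation}\label{e:main}
\lim_{i\to\infty}\frac{\log N_g(m_i)}{\log m_i}
=\lim_{i\to\infty}\frac{\log N_c(m_i)}{\log m_i}=\alpha,\qquad
\lim_{i\to\infty}\frac{\log p(m_i)}{\log m_i}=\alpha+1
\end{equation}
with $\alpha=2$. Their upper bound comes from counting the saddle connections
created when a rational polygon is perturbed. That count can be shortened to a
few lines, but it omits some of the new connections. Section \ref{s:chains}
explains both points. We have not been able to bound the omitted connections
by $n^{2+\e}$, so \emph{this note does not prove their theorem at full
strength}. Nor does it disprove it.

We prove \eqref{e:main} with a finite $\alpha\ge2$ (Theorem \ref{t:typical}).
The lower bound follows \cite{KNT}. The upper bound (Theorem \ref{t:all}) has
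a much worse exponent than the one they state. On the other hand it holds for
every polygon and all $n$, and it uses neither rational approximation nor
Masur's upper bound. We know of no earlier polynomial bound for arbitrary
polygons.

The upper bound rests on a count for translation surfaces which is polynomial
in the total cone angle $2\pi k$ (Theorem \ref{t:surface}). For comparison,
Vorobets' effective quadratic bound for cylinders has the constant
$(400k)^{(2k)^{2k}}$ \cite{Vo}. We subdivide intervals of directions so as to
decrease a sum of inverse lengths of saddle connections. The use of inverse
lengths is inspired by Eskin and Masur \cite{EM}. Controlling an iteration by a
total weight that changes geometrically is familiar from Clarkson's
reweighting method \cite{Cl}.

\section{Background material}
\subsection{Polygonal billiards}
Throughout, $Q$ is a simply connected polygon with $\ell$ sides. Two polygons
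are close if their corresponding vertices are close. Saddle connections of $Q$
are oriented, and sides are not counted among them; these conventions do not
affect \eqref{e:main}. A link is no longer than the diameter of $Q$, and an
orbit segment of unit length has a bounded number of links. Hence, for some
integer $C=C(Q)$ and all $n\ge1$,
\begin{equation}\label{e:gc}
N_c(n)\le N_g(Cn),\qquad N_g(n)\le N_c(Cn).
\end{equation}
A polygon is \emph{rational} if its angles lie in $\pi\mathbb Q$. Rational
polygons are dense. The only deep result used for our theorems is Masur's lower
bound \cite{Ma1}: every rational polygon satisfies
$\liminf_{t\to\infty}N_g(t)/t^2>0$.

The \emph{upper polynomial entropy} of $Q$ is
$\overline h_{poly}=\limsup_n\log p(n)/\log n$.

\subsection{Translation surfaces}
A \emph{translation surface} $X$ is a closed surface, possibly disconnected,
obtained from finitely many plane polygons by gluing their sides in pairs by
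translations. The vertices give a finite set $\Sigma\subset X$ of \emph{marked
points}. The cone angles at these points add up to $2\pi k$ for some integer
$k$. A saddle connection of $X$ is a straight segment which meets $\Sigma$
exactly at its ends. Only finitely many have length below a given bound. We
write $dz$ for area on $X$.

\section{Statements of results}
In the first three statements $K$ is an absolute constant.

\begin{theorem}\label{t:typical}
Let $\ell\ge3$. The space of $\ell$-gons contains a dense $G_\delta$-set $G$
such that every $Q\in G$ satisfies \eqref{e:main} for some
$\alpha\in[2,K\ell]$ and some strictly increasing sequence of integers
$(m_i)$.
\end{theorem}

The upper bound needs no genericity.

\begin{theorem}\label{t:all}
In every $\ell$-gon, $N_g(n)$, $N_c(n)$ and $p(n)$ are $O(n^{K\ell})$.
\end{theorem}

\begin{corollary}
Every $\ell$-gon has $\overline h_{poly}\le K\ell$, and every $Q\in G$ has
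$\overline h_{poly}\ge3$.
\end{corollary}

Theorem \ref{t:all} is obtained by unfolding from the following estimate.

\begin{theorem}\label{t:surface}
There are absolute constants $C_0$ and $q$ with the following property. If a
translation surface has total cone angle $2\pi k$ and no saddle connection
shorter than $s$, then it has at most $C_0k(kL/s)^q$ saddle connections of
length at most $L$.
\end{theorem}

The proof gives $q=10^6$ and $K=q+1$. We have not tried to improve these
values.

\section{Complexity of arbitrary polygonal billiards}
\subsection{Estimates in an interval of directions}
Let $X$ be a translation surface with no vertical saddle connection. Orient
each saddle connection from left to right, so that it has a vector $(x,y)$ with
$x>0$, and a slope $y/x$. The vertical rays cut a small neighborhood of
$\Sigma$ into $2k$ half-discs. We call the $k$ half-discs which open to the
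right \emph{sources}. Each saddle connection leaves from exactly one source.
Each source emits at least one, for instance an edge of a triangulation of $X$.

Fix $\eta=2^{-13}$. For a compact interval of slopes $J$, with midpoint $c$ and
length $|J|>0$, define the norm
\[
\|(x,y)\|_J=\max\Big\{|x|,\ \frac{\eta\,|y-cx|}{|J|}\Big\}.
\]
Let $\rho_v(J)$ be the least norm of a saddle connection leaving the source
$v$. We call $1/\rho_v(J)$ the \emph{weight} of $v$, and set
\[
\Psi(J)=\sum_v\frac1{\rho_v(J)},\qquad
\kappa_J(t)=\#\{v:\rho_v(J)\le t\}.
\]
In this subsection $r$ ranges over the integer powers of $2$. We use four
simple facts.
\begin{enumerate}
\item[(a)] If $J'\subset J$, then $\rho_v(J')\ge\rho_v(J)$. Indeed the
midpoints differ by at most $(|J|-|J'|)/2$, so the triangle inequality gives
$\|\cdot\|_J\le\|\cdot\|_{J'}$.
\item[(b)] If a saddle connection of length at most $L$ has slope in $J$, then
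its norm is $x\le L$, so $\Psi(J)\ge1/L$.
\item[(c)] For $\lambda>0$ we have
$\sum_r\kappa_J(\lambda r)/r\le2\lambda\Psi(J)$, by summing a geometric series
for each source.
\item[(d)] Applying a map $(x,y)\mapsto(x,\beta x+\gamma y)$, $\gamma\ne0$, to
$X$ and to the slopes preserves the numbers $\rho_v$. So we may assume that
$|J|=1$ and that a chosen point of $J$ is $0$. Then $|c|\le1/2$.
\end{enumerate}

By (b), an interval on which $\Psi$ is small contains no slope of a short
saddle connection. The next proposition lets us decrease $\Psi$ at a cost which
does not depend on $X$. Put $\lambda_2=1-\eta/4$, and $\lambda_j=3\cdot2^{-j}$
for $j\ge3$.

\begin{proposition}\label{p:cover}
For every $J$ there are families $\mathcal F_j$, $j\ge2$, of subintervals of
$J$ such that
\[
\#\mathcal F_j\le2^{31}16^j,\qquad
\Psi(J')\le\lambda_j\Psi(J)\quad\text{for all }J'\in\mathcal F_j .
\]
Together they cover all slopes of saddle connections in $J$, with at most one
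exception.
\end{proposition}

We start with two estimates on area. The \emph{box} of $v$ is the
parallelogram
\[
B_v(J)=\{(x,y):x>0,\ \|(x,y)\|_J<\rho_v(J)\}.
\]
Following straight rays from $v$ defines a map $e_v:B_v(J)\to X\setminus\Sigma$
which is locally a translation. As there is no vertical saddle connection,
$e_v$ also extends, still avoiding $\Sigma$, to the nonzero vertical vectors of
norm less than $\rho_v(J)$.

\begin{lemma}\label{l:overlap}
For given $J$ and $r$, a point of $X$ has at most $8$ preimages in total in the
boxes with $r\le\rho_v(J)<2r$.
\end{lemma}

\begin{proof}
Let $e_v(b)=e_{v'}(b')=z$ with $(v,b)\ne(v',b')$. The segment from $z$ with
vector $-b'$ ends at a marked point, in the source $v'$. In particular
$b\ne b'$. By symmetry assume that the first coordinate of $b-b'$ is
nonnegative. If $\|b-b'\|_J<r$, then by convexity $e_v$ is defined on the
segment from $b$ to $b-b'$, and it sends $b-b'$ to that marked point. This is
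impossible. So the preimages are $r$-separated. In the coordinates
$x$ and $\eta(y-cx)/|J|$ they lie in $(0,2r)\times(-2r,2r)$, which is covered
by $8$ half-open squares of side $r$.
\end{proof}

Let $a>0$. For $z$ outside a finite union of horizontal segments, the closed
horizontal segment of length $a$ centered at $z$ misses $\Sigma$. Slide it up
and down until it first meets $\Sigma$ in each direction. It sweeps out an
immersed rectangle, the \emph{rectangle of $z$}, whose height we denote by
$H_a(z)\in(0,\infty]$. The function $H_a$ is constant along the vertical axis
of this rectangle.

\begin{lemma}\label{l:height}
Let $M$ be the number of sources emitting a saddle connection with $x\le a$ and
$|y|\le h$. Then
\[
\int_{\{H_a\le h\}}\frac{dz}{H_a(z)}\le2aM .
\]
\end{lemma}

\begin{proof}
If $H_a(z)\le h$, the rectangle of $z$ has a marked point on its top and one on
its bottom. The segment joining them is a saddle connection with $x\le a$ and
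$|y|\le h$. Record its source $v$, whether its left end lies on the top or on
the bottom, and the distance $t\in[0,a)$ from that end to the left side of the
rectangle.

These data determine the rectangle: it is developed from $v$, and its height
$H(t)$ is the first at which another marked point is met. The point $z$ lies on
its axis, a vertical segment of length $H(t)$ at horizontal position $a/2-t$
relative to $v$. So each of the $2M$ choices of the first two data contributes
at most $\int_0^aH(t)\,H(t)^{-1}dt=a$.
\end{proof}

Next we show that $\Psi$ drops away from a single direction.

\begin{lemma}\label{l:one}
Every $J$ contains a point $\theta$ such that $\Psi(J')\le\lambda_2\Psi(J)$ for
each $J'\subset J$ whose midpoint is farther than $4|J'|/\eta$ from $\theta$.
\end{lemma}

\begin{proof}
Call $J'\subset J$ \emph{heavy} if $\Psi(J')>\lambda_2\Psi(J)$. Enlarge each
heavy $J'$ to the concentric closed interval of radius $4|J'|/\eta$. Compact
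intervals which meet pairwise have a common point, and each enlargement meets
$J$. So it suffices to show that any two enlargements meet.

Suppose not. By (d) we may assume that $|J|=1$ and that there are heavy
intervals $J^\pm$ with midpoints $c^-<0<c^+$ and $4|J^\pm|/\eta<|c^\pm|\le1$.
For each sign, (a) shows that the sources with
$\rho_v(J^\pm)>(1+\eta)\rho_v(J)$ contribute less than
$(1+\eta)\Psi(J)/4<\Psi(J)/3$ to $\Psi(J)$. Let $V$ be the set of sources for
which this inequality fails for both signs. Then $V$ contributes more than
$\Psi(J)/3$.

Let $v\in V$, $\rho=\rho_v(J)$ and $r\le\rho<2r$. There are saddle connections
$(x^\pm,y^\pm)$ leaving $v$ with
\[
x^\pm\le(1+\eta)\rho,\qquad
|y^\pm-c^\pm x^\pm|\le(1+\eta)\rho\,|J^\pm|/\eta<\rho\,|c^\pm|/2 .
\]
Thus $|y^\pm|\le2\rho$. Since $B_v(J)$ contains $(0,\rho)\times[-2\rho,2\rho]$,
we get $x^\pm\ge\rho$, and therefore $y^-<0<y^+$.

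Put $a=8\eta r$. Take a point $(x,y)$ between the two connections, with
$(1-\eta)\rho<x<\rho$, at whose image $H_a$ is defined. We have
$0<x^\pm-x<a/2$. So the rectangle of $e_v(x,y)$ cannot rise above the level
$y^+$: otherwise it would contain the last part of the upper connection,
including its marked end. Likewise it cannot descend below $y^-$. Its axis is
therefore the image of a vertical segment of $B_v(J)$ of length at most
$4\rho<8r$.

Let $f=1/H_a$ on $\{H_a\le8r\}$, and $f=0$ elsewhere. The integral of $f$ along
this axis is $1$. Integrating in $x$ gives $\int_{B_v(J)}f\circ e_v\ge\eta r$.

Let $n_r$ count the $v\in V$ with $r\le\rho_v(J)<2r$. A vector with $|x|\le a$
and $|y|\le8r$ has norm at most $9\eta r$. Hence Lemmas \ref{l:overlap} and
\ref{l:height} give
\[
n_r\,\eta r\le8\int_Xf\,dz\le128\,\eta r\,\kappa_J(9\eta r).
\]
By (c), the contribution of $V$ to $\Psi(J)$ is at most
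$\sum_rn_r/r\le2304\,\eta\,\Psi(J)<\Psi(J)/3$, a contradiction.
\end{proof}

There are infinitely many scales around $\theta$, and we must show that few of
them matter. By repeated halving toward $\theta$, cut each component of
$J\setminus\{\theta\}$ into closed intervals $I$ with
$|I|=\operatorname{dist}(I,\theta)$. We call these \emph{shells}. For $j\ge2$,
cut each shell into $2^j/\eta$ equal closed intervals, its \emph{$j$-pieces}.

\begin{lemma}\label{l:shells}
For each $j\ge2$, at most $2^{15}8^j$ shells have a $j$-piece $J'$ with
$\Psi(J')>3\cdot2^{-j}\Psi(J)$.
\end{lemma}

\begin{proof}
Put $\e=2^{-j}$, and assume $\theta=0$ and $|J|=1$. By symmetry it suffices to
prove the bound $2^{14}\e^{-3}$ for the shells $[\phi,2\phi]$ to the right of
$0$. Here $\phi\le1/2$ runs through a geometric progression of ratio $1/2$. In
each shell choose a $j$-piece $J_\phi$ maximizing $\Psi$, and let
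$c_\phi\in[\phi,2\phi]$ be its midpoint.

Given $v$ and $\phi$, let $(x,y)$ be a saddle connection from $v$ realizing
$\rho=\rho_v(J_\phi)$. Since $|J_\phi|=\eta\e\phi$,
\[
x\le\rho,\qquad|y-c_\phi x|\le\e\phi\rho .
\]
Call the pair $(v,\phi)$ \emph{narrow} if $x\le2\e\rho$, and \emph{wide}
otherwise. For a narrow pair, $|y-cx|\le\e\phi\rho+x/2\le2\e\rho$, so
$\rho_v(J)\le2\e\rho$. Hence the narrow pairs contribute at most $2\e\Psi(J)$
to each $\Psi(J_\phi)$.

For a wide pair with $r\le\rho<2r$ we have $\e\phi r<y<6\phi r$. The box
$B_v(J_\phi)$ contains the set $(0,\e r/2)\times(0,\e\phi r)$. From any point
$b$ of this set, one segment descends through the box to $(0,0)$ and another
rises through it to $(x,y)$. Both have horizontal extent less than $2r$, and
their images end at marked points. Thus $H_{4r}(e_v(b))\le y<6\phi r$ wherever
it is defined.

Let $n_{r,\phi}$ count the $v$ such that $(v,\phi)$ is wide and
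$r\le\rho_v(J_\phi)<2r$. Lemma \ref{l:overlap}, applied to $J_\phi$, gives
\[
n_{r,\phi}\,\e^2\phi r^2/2\le8\operatorname{area}\{H_{4r}\le6\phi r\}.
\]
Divide by $\phi$ and sum over the shells. We have $6\phi r\le3r$, and
$\sum_{\phi\ge H/(6r)}1/\phi\le12r/H$ for every $H>0$. So Lemma
\ref{l:height} gives
\[
\sum_\phi n_{r,\phi}
\le\frac{192}{\e^2r}\int_{\{H_{4r}\le3r\}}\frac{dz}{H_{4r}(z)}
\le\frac{1536}{\e^2}\,\kappa_J(4r).
\]
By (c), all the wide pairs together contribute at most
$\sum_{r,\phi}n_{r,\phi}/r\le2^{14}\e^{-2}\Psi(J)$ to $\sum_\phi\Psi(J_\phi)$.
A shell with $\Psi(J_\phi)>3\e\Psi(J)$ takes more than $\e\Psi(J)$ of this
amount, so there are at most $2^{14}\e^{-3}$ such shells.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:cover}]
Take $\theta$ from Lemma \ref{l:one}; it is the exceptional slope. Call a shell
\emph{$j$-good} if all its $j$-pieces satisfy $\Psi\le\lambda_j\Psi(J)$. By
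Lemma \ref{l:one} every shell is $2$-good. By (b), a shell containing the slope
of a saddle connection is $j$-good for only finitely many $j$. For each such
shell take the largest such $j$, and put its $j$-pieces in $\mathcal F_j$. The
shells used in $\mathcal F_j$ are not $(j+1)$-good, so Lemma \ref{l:shells}
gives $\#\mathcal F_j\le2^{15}8^{j+1}\cdot2^j/\eta=2^{31}16^j$.
\end{proof}

\subsection{Counting saddle connections and words}

\begin{proof}[Proof of Theorem \ref{t:surface}]
Rotate $X$ so that no saddle connection is vertical or horizontal. Choose $q$
so that $2^{31}\sum_{j\ge2}16^j\lambda_j^q\le1/2$; the value $q=10^6$ will do.
Let $D(J)$ be the number of slopes in $J$ of saddle connections of length at
most $L$. We claim that
\[
D(J)\le2(L\Psi(J))^q .
\]
We use induction on the least integer $m\ge0$ with $L\Psi(J)<\lambda_2^{-m}$.
If $m=0$, then $D(J)=0$ by (b). Otherwise $L\Psi(J)\ge1$, and the intervals of
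Proposition \ref{p:cover} have smaller $m$. Hence
\[
D(J)\le1+\sum_{j\ge2}2^{31}16^j\cdot2(\lambda_jL\Psi(J))^q
\le1+(L\Psi(J))^q\le2(L\Psi(J))^q .
\]
For $J=[-1,1]$ the norm of a vector is at least $\eta/4$ times its length, so
$\Psi(J)\le2^{15}k/s$. Each slope belongs to at most $k$ saddle connections,
one for each source. The remaining slopes are treated by rotating $X$ through
$\pi/2$.
\end{proof}

To pass from saddle connections to words we use a version of the argument of
\cite{CHT}. We include it because $Q$ need not be convex.

\begin{lemma}\label{l:words}
There is an integer $C=C(Q)$ such that for all $n\ge1$
\[
p(n)\le Cn\,(1+N_c(Cn)),\qquad nN_c(n)\le C\,p(Cn).
\]
\end{lemma}

\begin{proof}
Cut $Q$ by diagonals into $\ell-2$ triangles. Code each passage of an orbit
through a triangle by the triangle, the entry edge and the exit edge. Let
$w(n)$ count the words of length $n$ in this coding. The dual graph of the
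triangulation is a tree, so a link makes fewer than $\ell$ passages, and these
are determined by the sides at its ends. Thus $p(n)\le w(\ell n)$ and
$w(n)\le\ell\,p(n+1)$.

Unfold a word into a corridor of triangles. The lines which read the word are
the zero sets of the affine functions that are positive at the left vertices of
the corridor and negative at the right ones. These functions form an open
convex set. The word determines the triangle preceding it, so it has one or two
extensions to the left. By convexity and openness, it has two exactly when one
of its lines passes through the far vertex of that triangle.

Hence $w(n+1)-w(n)$ counts the words of length $n$ read by orbits which start
at a corner of a triangle, after they have crossed that triangle. Their initial
directions fill $3(\ell-2)$ open intervals. Remove the directions of the saddle
connections which make at most $n+1$ passages, and let $S(n)$ be their number.
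The word is constant on each remaining interval. Different intervals give
different words, by convexity and because the word determines the corner. So
\[
w(n+1)-w(n)=3(\ell-2)+S(n).
\]
Finally $S(n)\le N_c(n+1)$, and $S(m)\ge N_c(n)-2(\ell-3)$ for $m\ge\ell n$,
where the correction accounts for the diagonals of the triangulation. Summing
gives both inequalities.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:all}]
We truncate the unfolding of Zemlyakov and Katok \cite{ZK}. Let the sides of
$Q$ have directions $\beta_1=0,\beta_2,\dots,\beta_\ell$, and let $R_i$ be the
linear reflection fixing the direction $\beta_i$. Let $\Gamma_n$ be the set of
products of at most $n$ of the $R_i$. Such a product acts on angles by
$\psi\mapsto\pm\psi+2\sum_{i\ge2}d_i\beta_i$ with integers $|d_i|\le n$. Hence
$\#\Gamma_n\le2(2n+1)^{\ell-1}$.

Take disjoint copies of the polygons $gQ$, $g\in\Gamma_n$. Glue the $i$th side
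of $gQ$ to the $i$th side of $gR_iQ$ whenever both polygons are present. Then
take a second copy of the result, rotated through $\pi$, and glue each free
side to its own copy by a translation. This gives a translation surface $X_n$
with $k=(\ell-2)\#\Gamma_n=O(n^{\ell-1})$.

Let $s$ be the least distance from a vertex of $Q$ to a side not containing it.
No saddle connection of $X_n$ is shorter than $s$. Distinct saddle connections
of $Q$ with at most $n$ links unfold to distinct oriented saddle connections of
$X_n$, of length at most $n\operatorname{diam}Q$. Theorem \ref{t:surface} gives
\[
N_c(n)=O\big(n^{(\ell-1)(q+1)+q}\big)=O(n^{K\ell-1}),\qquad K=q+1 .
\]
The bounds on $N_g$ and $p$ follow from \eqref{e:gc} and Lemma \ref{l:words}.
\end{proof}

\section{Complexity of typical polygonal billiards}

\begin{proof}[Proof of Theorem \ref{t:typical}]
The first step is the persistence argument of \cite[Lemma 7]{KNT}. In its
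unfolding, a saddle connection crosses sides transversally and meets no vertex
except at its ends. The unfolding depends continuously on $Q$, so the
connection survives small perturbations. Therefore $Q\mapsto N_c^Q(n)$ is lower
semicontinuous, and the sets
\[
U_i=\{Q:N_c^Q(n)>n^{2-1/i}\text{ for some }n\ge i\}
\]
are open. By Masur's lower bound and \eqref{e:gc}, they contain all rational
$\ell$-gons. So $G=\bigcap_iU_i$ is a dense $G_\delta$-set.

For $Q\in G$ put $\alpha=\limsup_n\log N_c(n)/\log n$. Then $\alpha\ge2$, and
$\alpha\le K\ell$ by Theorem \ref{t:all}. Choose $n_1<n_2<\cdots$ realizing the
upper limit. Let $m_i=Cn_i$, where the integer $C$ is large enough for both
\eqref{e:gc} and Lemma \ref{l:words}. Then $N_g(m_i)$ and $N_c(m_i)$ are at
least $N_c(n_i)=m_i^{\alpha+o(1)}$, and
$p(m_i)\ge n_iN_c(n_i)/C=m_i^{\alpha+1+o(1)}$. The matching upper bounds follow
from $N_c(n)\le n^{\alpha+o(1)}$, again by \eqref{e:gc} and Lemma
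\ref{l:words}.
\end{proof}

\section{Saddle chains and the exponent two}\label{s:chains}
\subsection{One-sided chains}
As polygons converge to a rational polygon $Q$, a saddle connection may
degenerate to a \emph{saddle chain}. This is a segment in an unfolding of $Q$
made of several saddle connections or sides. The proof of \cite[Lemma 8]{KNT}
uses two assertions:
\begin{enumerate}
\item a chain through a given saddle connection lies in one of the two
extensions of that connection by one-sided continuity;
\item each pair of vertices on a chain creates at most one saddle connection
under perturbation.
\end{enumerate}
Thus the chains counted there keep all their intermediate vertices on the same
side.

Such chains are easy to count. A one-sided chain of length at most $t$ is
determined by a shortest piece $\gamma$, the side, and the numbers of pieces
before and after $\gamma$. Each of these two numbers takes at most
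$t/|\gamma|$ values. Masur's bound $N_g(t)=O(t^2)$ for rational polygons
\cite{Ma2}, summed over dyadic ranges of $|\gamma|$, shows that there are at
most
\[
2\sum_{|\gamma|\le t}(t/|\gamma|)^2=O(t^2\log t)
\]
one-sided chains. If they accounted for all new saddle connections, this would
give a short proof of the upper bound in \cite[Theorem 1]{KNT}.

\subsection{Chains which change sides}
They do not account for all of them. Assertions (1) and (2) allow at most two
saddle connections to degenerate to chains with a given first piece and a given
number of pieces. This already fails for the perturbation drawn in
\cite[Figure 2]{KNT}. Let $Q_\delta$ be the isosceles trapezoid whose base $AB$
and legs have length $1$, and whose angles at $A$ and $B$ are $\pi/2-\delta$.
Thus $Q_0$ is a square.

\begin{proposition}\label{p:example}
Let $j=2\cdot3^m$ with $m\ge0$. For all small $\delta>0$, the polygon
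$Q_\delta$ has at least $m+1$ saddle connections starting at $A$ which
degenerate, as $\delta\to0$, to the side $AB$ traversed $j$ times.
\end{proposition}

\begin{proof}
Unfold $Q_\delta$ repeatedly in its legs. The copies of the base become equal
consecutive chords $P_0P_1,P_1P_2,\dots$ of a circle, with $P_0=A$. For small
$\delta$ the convex polygon $P_0P_1\dots P_{j+1}$ lies in the unfolding and
misses the copies of the top side. So a path in this convex polygon which
reflects in the chords folds to a billiard orbit in $Q_\delta$.

Write $j=ud$ with $d$ odd; then $u\ge2$. Let $E_i$ be the chord
$P_{iu}P_{iu+1}$. For $1\le i\le d$, let $T_i$ be the convex hull of
$E_{i-1}\cup E_i$. The $T_i$ are congruent isosceles trapezoids. At each end of
their common leg $E_i$, the long base of one of $T_i,T_{i+1}$ meets the short
base of the other, so their angles there are supplementary. Unfolding
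$T_1,\dots,T_d$ across $E_1,\dots,E_{d-1}$ therefore gives a straight strip.
Its two boundary lines carry the vertices
\[
P_0,\ P_{u+1},\ P_{2u},\ P_{3u+1},\dots\qquad\text{and}\qquad
P_1,\ P_u,\ P_{2u+1},\ P_{3u},\dots
\]
Since $d$ is odd, $P_0$ and $P_j$ are opposite corners of the strip. The
diagonal joining them folds to a saddle connection of $Q_\delta$ with exactly
$d-1$ reflections in the base. As $\delta\to0$ the chords straighten, and this
connection degenerates as stated. Now take $d=1,3,\dots,3^m$.
\end{proof}

For $d\ge3$ the limiting chain changes sides at each reflection in the base, so
it is not one-sided. By persistence, these connections also occur on open sets
of quadrilaterals accumulating at the square.

Proposition \ref{p:example} contradicts the counting in the proof of
\cite[Lemma 8]{KNT}, but not the statement of that lemma. A chain with $j$
pieces has a priori $2^{j-1}$ choices of sides. To obtain $\alpha=2$ by this
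route, one must show that a suitable open set of perturbations realizes only
$n^{2+o(1)}$ chains of length at most $n$ in each polygon, counted with their
choices of sides. Theorem \ref{t:all} bounds this number by a polynomial. The
exponent $2$ remains unproved here.

\end{document}
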